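\documentclass{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\edim}{\operatorname{edim}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fbar}{\overline{\mathbb F}_p}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ia}{\mathfrak a}
\newcommand{\ib}{\mathfrak b}
\newcommand{\ie}{\mathfrak e}
\newcommand{\ifi}{\mathfrak f}
\newcommand{\ijac}{\mathfrak j}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main theorem}

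\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Alteration of an $F$-finite scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove de Jong's alteration theorem for $F$-finite schemes of any dimension. Every integral separated Noetherian scheme of characteristic $p$ with finite Frobenius morphism has a projective generically \'etale alteration which is regular, and on which a given proper closed subset becomes a strict normal crossings divisor. The proof approximates the singularities by a family of varieties and pulls back an alteration of this family which satisfies Sard's theorem.
\end{abstract}

\tableofcontents

\section*{Introduction}

\subsubsection*{Motivation}

One of the main uses of algebraization is to carry desingularization from varieties to general Noetherian schemes. In characteristic zero, Temkin~\cite{Tem08} deduced resolution of all quasi-excellent schemes from the case of varieties by means of Elkik's theorem~\cite{Elk}. For the needs of embedded resolution, Trushin~\cite{Tru} algebraized a rig-smooth affine formal scheme together with a rig-smooth closed subscheme. More recently, Gabber and Zavyalov~\cite{GZ} extended Elkik's theorem to arbitrary ideals of definition.

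In characteristic $p$, the result to be carried over is de Jong's theorem~\cite{dJ96}. Regular alterations exist for schemes of finite type over a field, over an excellent base of dimension at most two~\cite{dJ97}, and over a quasi-excellent base of dimension at most three. The last case is~\cite[Theorem~1.2.5]{Tem17} and rests on~\cite{CP}. For a general quasi-excellent scheme there is Gabber's weak local uniformization~\cite[Exp.~VII]{ILO}, which gives a covering by regular schemes that need not be proper over the base. As far as we know, a global theorem has been missing even for $F$-finite schemes, the usual setting of singularity theory in characteristic $p$. For instance, the description of $F$-rational rings by regular alterations in~\cite{BST} carries a finite type hypothesis. We prove the following result (Theorem~\ref{theorem:main}).

\begin{maintheorem}
Let $X$ be an integral separated Noetherian $F$-finite scheme of characteristic $p$, and let $Z\subsetneq X$ be a closed subset. There is a projective generically \'etale alteration $Y\to X$ such that $Y$ is regular and the preimage of $Z$ is a strict normal crossings divisor.
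\end{maintheorem}

\subsubsection*{The method, results, and relation to~\cite{Tem08} and~\cite{Tru}}

As in~\cite{Tem08}, we use Noetherian induction: a solution over an open set $U\subset X$ is extended over a generic point $x$ of the complement. There are three new difficulties. Firstly, rig-regular formal schemes need not be rig-smooth in characteristic $p$, see~\cite[\S4.2.2]{Tem11}. Secondly, we meet non-affine formal schemes with normal crossings divisors, to which~\cite{Elk} and~\cite{Tru} do not apply. Thirdly, an alteration which repairs the singularities over $x$ usually creates new ones over $U$. General position does not prevent this, since Bertini's theorem fails for linear systems pulled back along a ramified morphism. We deal with these difficulties by the following results.
\begin{itemize}
\item Lemma~\ref{lemma:bertini} is a Bertini theorem for $F$-finite schemes. It applies to linear systems pulled back along what we call a Sard morphism, and it preserves the Sard property.
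\item Theorem~\ref{theorem:strat} shows that an alteration of a family of varieties can be chosen to be a stratified submersion, up to a finite morphism. This supplies the Sard morphisms.
\item Lemma~\ref{lemma:coeff} uses the Sard property to find coefficient fields over which rig-regular pairs become rig-smooth.
\item Lemma~\ref{lemma:tube} and Proposition~\ref{prop:regular} replace algebraization. Instead of identifying a formal scheme with the completion of a variety, we map a vector bundle over it to a variety, so that an alteration of the variety pulls back to a regular scheme.
\end{itemize}

Several ideas are borrowed. Theorem~\ref{theorem:strat} is proved by de Jong's fibration into curves. Lemma~\ref{lemma:coeff} is in the spirit of Gabber's refinement of Cohen's theorem~\cite[Exp.~IV]{ILO}. The Jacobian ideal in Lemma~\ref{lemma:tube} plays the same role as in~\cite{Elk} and~\cite{Tru}, and the computation resembles N\'eron's smoothening~\cite[Chapter~3]{BLR90}. The Sard condition is analogous to the dimension hypothesis on direct images of singular supports in~\cite{Sai}.

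We do not control the degree or the Galois group of the alteration. Mixed characteristic and excellent schemes that are not $F$-finite are not treated.

\subsubsection*{General plan of the proof of Theorem~\ref{theorem:main}}

Suppose that $Y\to X$ solves the problem over $U$ and is Sard there, up to a finite morphism.

\paragraph{Step 1} An infinitesimal neighbourhood of the fibre of $Y$ over $x$ is defined over a finitely generated field. We embed it in a toric variety $A$ and spread it out over a parameter variety $S$. Theorem~\ref{theorem:strat} gives an alteration $W$ of a blow-up of $A\times S$, lying over an alteration $S_1$ of $S$. A first application of Bertini's theorem provides $Y$ with a morphism to $S_1$.

\paragraph{Step 2} We lift the embedding to a rational map from $Y$ to $A$ and consider the vector bundle $\NN$ of its small perturbations. The pull-back of $W$ to $\NN$ is regular over $x$ by a Jacobian computation. It is regular over $U$ because there the perturbations are arbitrary. A general multisection is the required new alteration.

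\subsubsection*{Structure of the paper}

Section~1 contains the conventions and Section~2 the Bertini theorems. Section~3 concerns varieties only. The induction is set up in Section~4, and the two steps above are carried out in Sections~4 and~5. Section~6 finishes the proof and gives an application.

\section{Conventions}

All schemes are Noetherian, separated and $F$-finite over $\Fp$. Such schemes are excellent~\cite[Theorem~2.5]{Kunz}. Products are taken over $\Fp$ unless a base is indicated. The sheaf $\Omega_Y=\Omega_{Y/\Fp}$ is coherent, and it is locally free if $Y$ is regular. Its fibre at $y$ is denoted by $\Omega_Y(y)$.

For a point $y$ put $\delta(y)=\dim_{\kappa(y)}\Omega_{\kappa(y)}$. For a set of points $C$, let $\delta(C)$ be the supremum of $\delta$ on $C$. This function replaces the dimension, because of the following facts.
\begin{enumerate}
\item If $y'$ is a specialization of $y$, then $\delta(y)-\delta(y')$ is the codimension of $y'$ in the closure of $y$, see~\cite[Proposition~2.3]{Kunz}.
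\item In a finitely generated field extension, $\delta$ grows by the transcendence degree.
\item There is an exact sequence $0\to\mm_y/\mm_y^2\to\Omega_Y(y)\to\Omega_{\kappa(y)}\to0$. Hence $\dim\Omega_Y(y)=\delta(y)+\edim\OO_{Y,y}$, where $\edim$ is the embedding dimension.
\end{enumerate}

A finite family of effective Cartier divisors on a regular scheme is \emph{transversal} if any $i$ of them meet in a regular subscheme of codimension $i$, possibly empty. A strict normal crossings (snc) divisor is the union of such a family. Its \emph{strata} are the connected components of the sets of points lying on exactly a given subfamily. The empty subfamily gives the open stratum. An \emph{alteration} is a proper surjective generically finite morphism of integral schemes.

Sections $\theta_\nu$ of a line bundle \emph{generate $1$-jets} at $y$ if, in a local trivialization, the vectors $(\theta_\nu(y),d\theta_\nu(y))$ span $\kappa(y)\oplus\Omega_Y(y)$. The products of such sections with generators of another line bundle again generate $1$-jets. Some power of an ample bundle has finitely many sections generating $1$-jets everywhere: on each affine open set $Y_\sigma$ take $1$ and functions whose differentials generate $\Omega_Y$, and clear denominators.

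\section{Bertini theorems}

\subsection{General constants}

A property holds for \emph{general} $c\in\Fbar^N$ if it holds whenever $c_1$ avoids a finite set, $c_2$ avoids a finite set depending on $c_1$, and so on. Finitely many such requirements can be met simultaneously. An object depending on $c$ is always formed after the finite \'etale base change to $\Fp(c)$.

\begin{lemma}\label{lemma:general}
Let $\Xi\to\A^N$ be any morphism. For general $c$, the fibre $\Xi_c$ satisfies $\delta(\Xi_c)\leqslant\delta(\Xi)-N$.
\end{lemma}
\begin{proof}
For all but finitely many $c_1$, the minimal polynomial of $c_1$, evaluated at the first coordinate, vanishes at no generic point of $\Xi$. On its zero locus $\delta$ drops by at least one. Repeat with the other coordinates.
\end{proof}

\subsection{Sard morphisms}

Let $\varphi\colon\Sigma\to A$ be a morphism essentially of finite type with $\Sigma$ regular. For $a\in A$, regard $\Omega_A(a)$ as an affine space over $\kappa(a)$. A point of this space is \emph{killed} by $\varphi$ if its pull-back vanishes at some field-valued point of $\Sigma$ over $a$. We say that $\varphi$ is \emph{Sard at $a$} if the killed points form a set of dimension at most $\edim\OO_{A,a}$. It is \emph{Sard} if this holds for all $a$.

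Suppose that $\alpha_1,\ldots,\alpha_l$ generate $\Omega_A$. Let $\Crit(\varphi)\subset A\times\A^l$ be the image of the closed set
$$
\Bigl\{(\sigma,\xi)\in\Sigma\times\A^l \Bigm| \sum\xi_i\varphi^*\alpha_i=0\mbox{ in }\Omega_\Sigma(\sigma)\Bigr\}.
$$
Then $\varphi$ is Sard at $a$ if and only if $\delta\leqslant l$ at all points of $\Crit(\varphi)$ over $a$.

By an \emph{embedding} we mean a monomorphism essentially of finite type which preserves residue fields. Examples are immersions, localizations and inclusions of fibres. A \emph{subimmersion} is a smooth morphism followed by an embedding. Subimmersions are stable under base change.

\begin{lemma}\label{lemma:sard}
Let $\varphi\colon\Sigma\to A$ be as above.
\begin{enumerate}
\item If $\varphi$ is a subimmersion, then it is Sard.
\item The Sard property is preserved by precomposition with a smooth morphism and by smooth base change.
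\item If $\iota$ is an embedding, then $\varphi$ is Sard if and only if $\iota\varphi$ is.
\item If $\Sigma$ is a finite union of regular subschemes which are Sard over $A$, then $\varphi$ is Sard.
\item The points at which $\varphi$ is not Sard lie in a closed set at whose generic points $\varphi$ is not Sard.
\end{enumerate}
\end{lemma}
\begin{proof}
In~(1), all killed covectors lie in $\mm_a/\mm_a^2$. In~(2), a smooth precomposition kills no new covectors. A smooth base change of relative dimension $e$ increases $l$ by $e$ and replaces $\Crit(\varphi)$ by its base change. In~(3), the same generators serve for both targets. In~(4), a covector killed on $\Sigma$ at $\sigma$ is killed on any subscheme through $\sigma$. For~(5), note that $\Crit(\varphi)$ contains the generic points of its closure, and take the images of those with $\delta>l$.
\end{proof}

\subsection{Slices}

\begin{lemma}\label{lemma:bertini}
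Let $\varphi\colon\Sigma\to T$ be Sard. Consider sections
$$
f_i=f_i^0+\sum_\nu c_{i\nu}\theta_{i\nu},\qquad 1\leqslant i\leqslant M,
$$
of line bundles on $T$, where for each $i$ the $\theta_{i\nu}$ generate $1$-jets at the points of $\varphi(\Sigma)$. Let $H$ be their zero scheme in $\Sigma$. The following holds for general $c$.
\begin{enumerate}
\item $H$ is regular and has codimension $M$ at each of its points.
\item Given $\psi\colon T\to A$ essentially of finite type with $\psi\varphi$ Sard, the morphism $H\to A$ is Sard.
\item Given a locally closed set $C\subset T$ on which the $\theta_{i\nu}$ generate, the zero locus of the $f_i$ in $C$ has $\delta\leqslant\delta(C)-M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(3) is Lemma~\ref{lemma:general} for the incidence scheme. For the rest we may assume $M=1$, since~(2) with $\psi=\mathrm{id}$ allows us to iterate. We may also assume that $T$ and $A$ are affine and the line bundle is trivial. Let $N$ be the number of constants and let $\alpha_1,\ldots,\alpha_l$ generate $\Omega_A$. Let $\Xi\subset T\times\A^l\times\A^N$ be the image of the closed set of triples $(\sigma,\xi,c)$ such that
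$$
f(\sigma)=0,\qquad df=\sum\xi_i\psi^*\alpha_i\quad\mbox{in }\Omega_\Sigma(\sigma).
$$
Take a point of $\Xi$ over $t\in T$. The covector $\eta=df(t)-\sum\xi_i\psi^*\alpha_i$ is killed by $\varphi$, so its transcendence degree over $\kappa(t)$ is at most $\edim\OO_{T,t}$. When $t$, $\xi$ and $\eta$ are given, $c$ satisfies $1+\dim\Omega_T(t)$ independent linear equations. Hence at our point
$$
\delta\leqslant\delta(t)+\edim\OO_{T,t}+l+N-1-\dim\Omega_T(t)=l+N-1.
$$
The same bound holds on the closure of $\Xi$. By Lemma~\ref{lemma:general}, $\delta(\Xi_c)\leqslant l-1$ for general $c$.

The same count with $l=0$ shows that $df$ vanishes at no point of $H$. This proves~(1). Now let $\sum\xi_i\alpha_i$ be killed on $H$ at $\sigma$. Its pull-back to $\Omega_\Sigma(\sigma)$ equals $\lambda\,df$ for some $\lambda$. If $\lambda=0$, then $\xi$ belongs to $\Crit(\psi\varphi)$. Otherwise $\xi/\lambda$ comes from $\Xi_c$. In both cases $\delta\leqslant l$, which proves~(2).
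\end{proof}

\begin{remark}\label{remark:slices}
We will apply the lemma to all strata of a transversal family at once. Then the zero scheme in the ambient regular scheme is regular, and the restricted family is transversal.

Suppose also that $T$ lies over an integral scheme $X$ and that the generic fibre of $\Sigma\to X$ is smooth. This fibre is Sard over $X$, so by~(2) no nonzero covector at the generic point of $X$ is killed on $H$. Therefore a component of $H$ which dominates $X$ and is generically finite over it is generically \'etale over it.
\end{remark}

\begin{lemma}\label{lemma:finite}
Let $\LL_1,\ldots,\LL_M$ be ample bundles on an integral scheme $B$. Let $\NN$ be the total space of their sum, with tautological sections $z_i$, and let $T\to\NN$ be finite and surjective. There are an integer $e$ and sections $\theta_{i\nu}$ of $\LL_i^e$ on $T$, generating $1$-jets everywhere, such that for every $c$ the zero scheme of
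$$
f_i=z_i^e+\sum_\nu c_{i\nu}\theta_{i\nu},\qquad 1\leqslant i\leqslant M,
$$
is finite and surjective over $B$.
\end{lemma}
\begin{proof}
Each $\LL_i$ is ample on $T$. Choose $e_0$ and finitely many sections $\theta$ of the bundles $\LL_i^{e_0}$ on $T$ generating $1$-jets. They are integral over $\OO_\NN$. Hence there is $e_1$ such that
$$
|\theta|\leqslant\max(1,|z_1|,\ldots,|z_M|)^{e_1}
$$
at every point of $T$ with values in a valued field centred on $B$. Take $e>\max(e_0,e_1)$ such that the $\LL_i^{e-e_0}$ are globally generated on $B$, and multiply the $\theta$ by their generators. If $\max|z_i|>1$, then $|f_i|>1$ for an index attaining the maximum. So the affine morphism $(f_i)$ from $T$ to the total space of $\bigoplus\LL_i^e$ is proper, and hence finite. It is surjective over a component of the base change of $B$ to $\Fp(c)$, because source and target have the same $\delta$. Our scheme is the preimage of the zero section.
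\end{proof}

\section{Alterations of varieties}

In this section a variety is an integral projective scheme over $\Fbar$, and products are over $\Fbar$.

\subsection{Toroidal varieties}

A variety $W$ with a boundary divisor $\partial W$ is \emph{toroidal} if \'etale locally it is a normal toric variety with its toric boundary. Its strata are the smooth connected subschemes given locally by the orbits. We use the following standard facts.
\begin{enumerate}
\item[(T1)] A Cartier divisor supported in $\partial W$ is a union of strata.
\item[(T2)] The strata of a log blow-up of $W$ are smooth over strata of $W$. Some log blow-up is smooth with snc boundary~\cite[\S5]{Niz}.
\item[(T3)] For a rational map from a variety $B$ to a projective scheme, there is a closed set $Z\subsetneq B$ with the following property. If $W\to B$ is dominant and the preimage of $Z$ lies in $\partial W$, then the map becomes a morphism on a log blow-up of $W$. Indeed, take for $Z$ the zeros of the nonzero homogeneous coordinates of the map. On $W$ these coordinates are monomials up to units.
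\item[(T4)] Let $C\to W$ be a projective semistable curve with geometrically connected fibres, smooth outside $\partial W$, with disjoint sections in its smooth locus. Then $C$ is toroidal, with boundary formed by the sections and the preimage of $\partial W$, and its strata are smooth over strata of $W$. This follows from the local equation of a node, in which $uv$ equals a monomial; see~\cite[Exp.~VI, \S1]{ILO}.
\end{enumerate}

\subsection{Fibration into curves}

\begin{lemma}\label{lemma:fibration}
Let $V\to S$ be a flat morphism of varieties with geometrically reduced fibres of dimension $d\geqslant1$, whose generic fibre is geometrically normal and integral. Let $Z\subset V$ be a reduced closed subscheme with fibres of dimension less than $d$ and geometrically reduced generic fibre. Put $B=S\times\PP^{d-1}$. There are a closed set $\Gamma\subset V$ finite over $S$, a modification $V'\to V$ which is an isomorphism outside $\Gamma$, an $S$-morphism $V'\to B$, and a Cartier divisor $Z'\subset V'$ such that
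\begin{enumerate}
\item $Z'$ contains the preimages of $Z$ and $\Gamma$, and the preimage $\Gamma'$ of $\Gamma$ is the support of a Cartier divisor;
\item $Z'$ is finite and generically \'etale over $B$, and $V'\setminus Z'$ is smooth over $B$;
\item the generic fibre of $V'\to B$ is a smooth geometrically connected curve.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the union of $Z$ and the non-smooth locus of $V\to S$. Its fibres have dimension less than $d$. Put $\mu=\dim B+1$. Take general sections $a_0,\ldots,a_{d-1}$ of a very ample bundle which separates $1$-jets at any $\mu$ distinct points, and let $\Gamma$ be their zero locus. Let $V'\subset V\times\PP^{d-1}$ be defined by the condition that the vector $(a_i(v))$ lies on the given line. Write $C_\beta$ for the fibre over $\beta\in B$.

Call a point of $C_\beta$ special if it lies in $N\cup\Gamma$, or if $C_\beta$ is not a smooth curve at it. Fix $\beta$ and a point $v$ of the corresponding fibre of $V$. For $v$ to be a special point of $C_\beta$, the $1$-jets of the $a_i$ at $v$ must satisfy $d-1$ conditions if $v\in N$, and at least $d$ conditions otherwise. Thus, for general $a_i$, the tuples $(\beta,v_1,\ldots,v_\mu)$ with distinct special points $v_i\in C_\beta$ form a set of dimension at most $\dim B<\mu$. Hence the closed set $N'$ of special points is finite over $B$, and $\Gamma$ is finite over $S$.

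The scheme $V'$ is locally defined by $d-1$ equations and $\dim(\Gamma\times\PP^{d-1})<\dim V$. So $V'$ is irreducible, and we give it the reduced structure. It is smooth over $B$ outside $N'$, and $\Gamma'$ is locally defined by one of the $a_i$. The classical Bertini theorem on a general fibre of $V\to S$ gives~(3) and shows that $N'$ is generically \'etale over $B$.

Finally, let $Z'$ be the divisor of a general section of a high power of an ample bundle vanishing on $N'$. The same count, for $\mu$ points of $C_\beta\setminus N'$, shows that $Z'$ is finite over $B$. By Bertini's theorem it is reduced on a general $C_\beta$.
\end{proof}

\subsection{A stratified form of de Jong's theorem}

\begin{theorem}\label{theorem:strat}
Let $V\to S$ be a surjective morphism of varieties with geometrically reduced generic fibre, and let $Z\subsetneq V$ be closed. There are a projective alteration $\widetilde S\to S$ and a closed set $\widetilde Z\subsetneq\widetilde S$ with the following property. Let $S_1\to\widetilde S$ be an alteration with $S_1$ toroidal and with the preimage of $\widetilde Z$ contained in $\partial S_1$. Then there are a toroidal variety $W$, a variety $W_1$, and morphisms
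$$
W\to W_1\to V\times_SS_1
$$
such that
\begin{enumerate}
\item the first morphism is birational, the second is finite and generically \'etale, and the generic fibre of $W\to S_1$ is geometrically integral;
\item the preimages of $Z$ and $\partial S_1$ lie in $\partial W$;
\item every stratum of $W$ is smooth over a stratum of $S_1$;
\item every stratum of $W$ is smooth over a locally closed subscheme of $W_1$.
\end{enumerate}
\end{theorem}
\begin{proof}
By~(T2), the conclusion survives log blow-ups of $W$. We use induction on the relative dimension $d$. If $d=0$, take $\widetilde S=V$, $\widetilde Z=Z$ and $W=W_1=S_1$. Let $d\geqslant1$.

\emph{Preparation.} We are free to alter $S$, and to replace $V$ by a finite modification of a dominating component of its base change. Thus we may assume that the generic fibre of $V$ is geometrically normal and integral, and that the generic fibre of $Z$ is geometrically reduced.

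We may further assume that $V\to S$ is flat with geometrically reduced fibres. This is a form of the reduced fibre theorem~\cite{BLR95}. Namely, flat families of geometrically reduced schemes finite over a projective space, with fixed numerical invariants, form an algebraic stack with finite stabilizers and a proper coarse space~\cite[Theorem~0.4]{AK}. Such a stack has a finite cover by a scheme~\cite[Theorem~2.7]{EHKV}. So the generic fibre extends to such a family over an alteration of $S$.

Flatten the horizontal part of $Z$ by~\cite[5.2.2]{RG}, and include the image of its vertical part in $\widetilde Z$. Take $S$ normal and apply Lemma~\ref{lemma:fibration}.

\emph{Construction.} We use the stable modification theorem~\cite[Theorems~1.1 and~1.5, Corollary~1.3]{Tem10}. It says that a flat curve with a flat multisection and semistable generic fibre acquires, over a normal generically \'etale alteration of the base, a projective semistable modification which is an isomorphism over the semistable locus. After flattening, it applies to $(V',Z')$. We obtain a projective generically \'etale alteration $B^\sharp\to B$ and a semistable marked curve $C\to B^\sharp$. It has a morphism to $V'\times_BB^\sharp$ which is an isomorphism over $V'\setminus Z'$.

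Let $\widetilde B$ be the normalization of $B$ in a finite separable extension which contains the function field of $B^\sharp$ and splits the generic fibre of $Z'$. Each component of $Z'$ is finite and surjective over the normal variety $B$, hence universally open over it. Therefore $Z'\times_B\widetilde B$ is set-theoretically a union of sections. For the same reason $\Gamma'\times_B\widetilde B$ is a union of some of these sections.

Apply the induction hypothesis to $\widetilde B\to S$ and a large closed subset of $\widetilde B$. It provides $\widetilde S$, $\widetilde Z$ and, for each $S_1$, morphisms $W'\to W_1'\to\widetilde B\times_SS_1$. By~(T3) we may assume that $W'$ maps to $B^\sharp$. We may also assume that, outside $\partial W'$, the pull-back of $C$ is smooth and coincides with the pull-back of $(V',Z')$. Put $W=C\times_{B^\sharp}W'$. By~(T4), it is toroidal and satisfies~(2) and~(3).

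Let $W^+$ be the closure of the generic fibre in $V'\times_BW_1'$. Let $W^+\to W_1\to V\times_SS_1$ be the Stein factorization. Then~(1) holds. Since $W^+$ is finite over $V'\times_SS_1$, the morphism $W^+\to W_1$ is an isomorphism away from $\Gamma$.

\emph{Proof of~(4).} Let $\Sigma$ be a stratum of $W$ lying over a stratum $\Sigma'$ of $W'$. By induction, $\Sigma'$ is smooth over a locally closed subscheme $\Sigma'_0\subset W_1'$. By~(T1), the preimages of $Z'$ and $\Gamma'$ in $W$ are unions of strata. So there are three cases.

If $\Sigma$ avoids $Z'$, it is open in $(V'\setminus Z')\times_B\Sigma'$. Hence it is smooth over $(V'\setminus Z')\times_B\Sigma'_0$, which is locally closed in $W_1$.

If $\Sigma$ maps into $Z'\setminus\Gamma'$, then, being irreducible, it maps into one section of $W^+\to W_1'$. So it is smooth over an open part of the copy of $\Sigma'_0$ in this section.

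If $\Sigma$ maps into $\Gamma'$, it maps into a section of $W^+\to W_1'$ lying over $\Gamma$. The image of this section in $W_1$ is finite over $S_1$. The direct image of $\OO_{W_1'}$ on $S_1$ equals $\OO_{S_1}$, by~(1) for $W'$ and the normality of $S_1$. Hence the map from this section to $W_1$ factors through a section of $W_1\to S_1$, and~(4) follows from~(3).
\end{proof}

\begin{corollary}\label{cor:absolute}
Let $S$ be a variety with a closed set $Z\subsetneq S$ and a rational map to a projective scheme. There is a generically \'etale alteration $S_1\to S$ on which the map is defined, with $S_1$ smooth and with an snc boundary containing the preimage of $Z$. It factors as $S_1\to S_0\to S$, where the first morphism is birational and is a subimmersion on each stratum, and the second is finite.
\end{corollary}
\begin{proof}
Apply the theorem over a point, and use~(T3) and~(T2).
\end{proof}

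\section{Partial alterations}

\subsection{The induction hypothesis}\label{section:setup}

In Sections~4 and~5, $X$ is an integral scheme with a globally generated ample bundle $\MM$, and $Z\subsetneq X$ is closed. Let $U\subset X$ be a dense open set. A \emph{solution over $U$} is a diagram of integral schemes $Y\to X'\to X$ such that
\begin{enumerate}
\item $Y\to X$ is a projective generically \'etale alteration, and $X'\to X$ is finite and surjective;
\item over $U$, the scheme $Y$ is regular, the preimage of $Z$ is an snc divisor, and its strata are Sard over $X'$.
\end{enumerate}
When a construction yields a reducible scheme satisfying~(2), we pass to a component dominating $X$ and replace $X'$ by its image. This is harmless by Lemma~\ref{lemma:sard}(3).

Fix a solution over $U\ne X$ and a generic point $x$ of $X\setminus U$. The set $U\cup\{x\}$ is stable under generization. The subscript $x$ denotes base change to $\Spec\OO_{X,x}$. Write $X'_x=\Spec R$, let $\mm$ be the Jacobson radical of the semilocal ring $R$, and put
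$$
\kappa=R/\mm,\qquad r=\delta(x),\qquad d=\delta(X)-r.
$$

\subsection{Coefficient fields}

\begin{lemma}\label{lemma:coeff}
After a finite extension of constants, there are $b_1,\ldots,b_r\in R$ which form a $p$-basis of each factor of $\kappa$, and whose differentials are linearly independent at every point of every stratum over $U_x$.
\end{lemma}
\begin{proof}
We may assume $r>0$. Let $dy_1,\ldots,dy_l$ generate $\Omega_{X'}$ over an affine neighbourhood of $x$, and put $b_i=\sum c_{i\nu}y_\nu$. Let $\varphi$ be the morphism to $X'$ from a stratum over $U$, or from a closed point of $X'_x$. In both cases $\varphi$ is Sard. Consider the triples $(a,[\lambda],c)$, with $[\lambda]\in\PP^{r-1}$, such that $(a,(\sum_i\lambda_ic_{i\nu})_\nu)\in\Crit(\varphi)$. On this set, and hence on its closure,
$$
\delta\leqslant l+(r-1)+(rl-l).
$$
By Lemma~\ref{lemma:general}, for general $c$ the remaining pairs $(a,[\lambda])$ have $\delta\leqslant r-1$. But every point of $X'_x$ has $\delta\geqslant r$.
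\end{proof}

Fix such $b_i$. For every $j$, Cohen's theorem gives a unique ring section $\kappa\to R/\mm^j$ whose image contains the $b_i$. We use it to regard $R/\mm^j$ as a $\kappa$-algebra.

Let $I\subset\OO_{X'}$ be the radical ideal of the preimage of $X\setminus U$, so that $I_x=\mm$. After blow-ups of $Y$ which change nothing over $U$, we may assume the following. The ideal $I\OO_Y$ is invertible, say $I\OO_Y=\OO_Y(-E)$. The preimage of $Z$ is the support of a Cartier divisor. Its components over $U$ extend to effective Cartier divisors $Z_1,\ldots,Z_\ell$ on $Y$. In particular, the preimage of $Z$ lies in $E\cup Z_1\cup\ldots\cup Z_\ell$.

\subsection{Change of the base}

\begin{proposition}\label{prop:base}
Let $j\geqslant1$, let $K_0=\Fp(u_1,\ldots,u_k)$ be a rational function field, and let $K_0\to\kappa$ be a homomorphism. Let $q>1$ be a power of $p$, and give $\PP^k$ the affine coordinates $u_i^{1/q}$. Let $S_1\to S_0\to\PP^k$ be morphisms of integral projective $\Fp$-schemes, where $S_1$ is smooth with an snc boundary. Assume that the first morphism is birational and is a subimmersion on each stratum, and that the second is finite, surjective and generically \'etale.

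Then there is a solution $Y_1\to X_1\to X$ over $U$, with $X_1$ finite over $X'$ and $Y_1$ closed in $(Y\times_{X'}X_1)\times S_1$, such that
\begin{enumerate}
\item over $U$, the preimages of the $Z_i$ and of the components of $\partial S_1$ form a transversal family whose strata are Sard over $X_1$;
\item writing $X_{1,x}=\Spec R_1$, the ring $R_1/\mm R_1$ is reduced;
\item $Y_{1,x}\to S_1$ factors through a morphism from $X_{1,x}$ to the generic point of $S_1$, and the resulting map $K_0\to R_1/\mm^jR_1$ is the one induced by $K_0\to\kappa$.
\end{enumerate}
\end{proposition}
\begin{proof}
Below we replace $\MM$ by a high power as needed, and $\sigma$ denotes a section of $\MM$, invertible at $x$, which clears the denominators of the given elements.

Step 1. We extract $q$-th roots from $\kappa$. In the total space of $\MM^{\oplus r}$ over $X'$, consider the equations
$$
z_i^q-\sigma^qb_i+\sum_\nu c_{i\nu}\theta_\nu=0,\qquad 1\leqslant i\leqslant r.
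$$
Here each $\theta_\nu$ is either a section of $I^j\MM^q$, or the product of some $z_l$ with a section of $I^j\MM^{q-1}$. We choose them to generate $1$-jets over $U$. The equations define a finite flat cover of $X'$. Up to an extension of constants, its reduction modulo $\mm^j$ is the spectrum of $(R/\mm^j)\otimes_\kappa\kappa^{1/q}$.

The strata of the pull-back of $Y$ to the total space are Sard over this space, by Lemma~\ref{lemma:sard}(2). Lemma~\ref{lemma:bertini} and Remark~\ref{remark:slices} show that, for general $c$, the pull-back of $Y$ to the cover gives a solution over $U$, on which the $Z_i$ remain transversal. We replace $Y$ and $X'$ by it and extend the ideals $I$ and $\mm$. Now $R/\mm$ is still reduced, and there are $v_i\in R$ with $v_i^q\equiv u_i$ modulo $\mm^j$. Put $v_0=1$.

Step 2. Let sections $t_\alpha$ generate $I^j\MM$. Let $\NN$ be the total space of a sum of copies of $\MM$ over $X'$, with coordinates $z_{i\alpha}$ for $0\leqslant i\leqslant k$. Let $M$ be its rank. Put
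$$
v_i'=\sigma^2v_i+\sum_\alpha t_\alpha z_{i\alpha}.
$$
Let $\widehat S_0=\Spec\bigoplus_{e\geqslant0}H^0(S_0,\OO(e))$, a finite cover of $\A^{k+1}$. Let $\widehat S_1$ be the total space of $\OO(-1)$ over $S_1$. Its boundary consists of the zero section and the preimage of $\partial S_1$. Every stratum of $\widehat S_1$ maps to $\widehat S_0$ by a subimmersion: those in the zero section go to the vertex, and for the others this is our hypothesis.

A local trivialization of $\MM$ turns $v'$ into a morphism $\NN\to\A^{k+1}$. The schemes
$$
T_0=\NN\times_{\A^{k+1}}\widehat S_0,\qquad T=Y\times_{X'}\NN\times_{\A^{k+1}}\widehat S_1
$$
glue by the action of $\Gm$. Over $U$, the morphism $\NN\to X'\times\A^{k+1}$ is smooth. So there $T\to T_0$ is locally a smooth base change of $Y\times\widehat S_1\to X'\times\widehat S_0$. Hence $T$ is regular over $U$, and the $Z_i$ together with the boundary of $\widehat S_1$ form a transversal family on it. Its strata are Sard over $T_0$ by Lemma~\ref{lemma:sard}(2) and~(3).

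The fibre of $\NN$ over $x$ maps to the generic point of $\PP^k$. So the fibre of $T_0$ over $x$ is \'etale over that of $\NN$. It is therefore regular, and it is Sard over $T_0$ by Lemma~\ref{lemma:sard}(1).

Let $X_1\subset T_0$ be a general zero scheme given by Lemma~\ref{lemma:finite}, and let $Y_1\subset T$ be its preimage. Apply Lemma~\ref{lemma:bertini} to the strata over $U$, with $\psi=\mathrm{id}$. This gives~(1), and it shows that $\delta=\delta(X)$ on each component of $Y_1$ over $U$. Since $Y_1\to X$ is surjective, some component is an alteration of $X$. It is generically \'etale by Remark~\ref{remark:slices}.

Applied to the fibre of $T_0$ over $x$, Lemma~\ref{lemma:bertini} gives~(2). Finally, $X_{1,x}$ maps to the generic point of $S_0$, over which $\widehat S_1\to\widehat S_0$ is an isomorphism. Since $v_i'/v_0'\equiv v_i$ modulo $\mm^j$, we get~(3).
\end{proof}

\section{Approximation by a variety}

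We keep the notation of Section~4. A local equation of $E$ is denoted by $t$, and $g_i$ is the canonical section of $\OO_Y(Z_i)$.

\subsection{The Jacobian ideal}

Using local equations of the $Z_i$, define
$$
\Omega^{\log}_Y=\Bigl(\Omega_Y\oplus\bigoplus_i\OO_Y\dlog g_i\Bigr)\Big/(dg_i-g_i\dlog g_i).
$$
These modules glue, and the same formula defines relative logarithmic differentials. Over $U$ the sheaf $\Omega^{\log}_Y$ is locally free of rank $\delta(X)$. Its fibre at a point contains the cotangent space of the stratum through this point. By Lemma~\ref{lemma:coeff}, the sheaf
$$
Q=\Omega^{\log}_{Y_x}/(db_1,\ldots,db_r)
$$
is locally free of rank $d$ outside $E$. So its $d$-th Fitting ideal $\ifi$ contains $t^h$ for some $h\geqslant1$. Extend $\ifi$ to an ideal on $Y$ containing $\OO_Y(-hE)$. Let $\widetilde Y$ be the blow-up of this ideal, and write $\ifi\OO_{\widetilde Y}=\OO(-G)$.

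Put $j=2h+3$. Let $E_i\subset Y_x$ be the subscheme $t^i=0$. Then $E_j$ is a projective $\kappa$-scheme. Since the $db_i$ generate $\Omega_\kappa$, we have
\begin{equation}\label{eq:Q}
Q|_{E_{j-1}}=\Omega^{\log}_{E_j/\kappa}|_{E_{j-1}}.
\end{equation}

\subsection{The model}\label{section:model}

Let $\LL_0$ be a high power of an ample bundle on $Y$, and put $\LL_i=\LL_0(Z_i)$. We require, for $0\leqslant i\leqslant\ell$, that $\LL_i(-2E-G)$ be ample on $\widetilde Y$, that $\LL_i$ be very ample on $E_j$, and that its sections on $E_j$ lift to $Y_x$.

The data $E_1\subset E_j$, $\LL_i$, $g_i$ descend to a subring $\kappa_0\subset\kappa$ which is a product of finitely generated fields, one in each factor of $\kappa$. We may assume that these fields have the same transcendence degree $k$. Separating transcendence bases make $\kappa_0$ a finite \'etale algebra over $K_0=\Fp(u_1,\ldots,u_k)$. Let $E^0_1\subset E^0$ be the descended schemes, regarded as projective $K_0$-schemes. Then $E_j$ is open and closed in $E^0\otimes_{K_0}\kappa$.

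Choose $m\geqslant2\delta(X)$ and tuples $a_i=(a_{i0},\ldots,a_{im})$ of sections of $\LL_i$ on $E^0$, each of which embeds $E^0$ in $\PP^m_{K_0}$. Pull them back to $E_j$ and lift them to $Y_x$. Put
$$
A=\bigl((\A^{m+1}\setminus0)^{\ell+1}\times\A^\ell\bigr)\big/\Gm^{\ell+1},
$$
where $(\lambda_0,\ldots,\lambda_\ell)$ multiplies the coordinates $a_i$ by $\lambda_i$ and $g_i$ by $\lambda_i/\lambda_0$. This is the total space of a sum of $\ell$ line bundles over $(\PP^m)^{\ell+1}$. Let $\bar A$ be the corresponding fibre product of $\PP^1$-bundles, and let $D_i\subset\bar A$ be the divisor $g_i=0$. Put
$$
n=\dim A=m(\ell+1)+\ell,\qquad\rho=n-d.
$$
The sections $(a,g)$ define a closed immersion $E^0\subset A_{K_0}$ and a morphism $Y_x\to A$. The latter induces a closed immersion $E_j\subset A_\kappa$.

Let $\ia$ and $\ie$ be the ideals of $E^0_1$ and $E^0$ in $A_{K_0}$. Let $\partial_1,\ldots,\partial_n$ be a local basis of the $K_0$-derivations which are logarithmic along the $D_i$. For local sections $f_1,\ldots,f_\rho$ of $\ie$, form the $\rho\times(n+1)$ matrix with rows
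$$
(f_\lambda,\ \partial_1f_\lambda,\ \ldots,\ \partial_nf_\lambda).
$$
Call a maximal minor \emph{augmented} if it involves the first column, and \emph{Jacobian} otherwise. Letting the $f_\lambda$ vary, define
$$
\ijac=\ia^{h+1}+(\mbox{Jacobian minors}),\qquad\ib=\ia^2\ijac^2+(\mbox{augmented minors}).
$$
These ideals are coherent, since denominators can be taken to be $p$-th powers. Their zero sets lie in $E^0$.

Choose a projective modification $S$ of $\PP^k$, with function field $K_0$, such that the closure $\bar E$ of $E^0$ in $\bar A\times S$ is flat over $S$. Its fibres have dimension less than $d$. Extend $\ia\ijac\ib$ to an ideal of $\bar A\times S$ with zero set $\bar E$, and let $V$ be the blow-up of this ideal.

Apply Theorem~\ref{theorem:strat} to $V\to S$, with the closed set formed by the preimages of $\bar E$, of the $D_i$, and of $\bar A\setminus A$. Enlarge the function field of the resulting $\widetilde S$ to a finite separable extension of $\Fbar K_0^{1/q}$, for some $q>1$. Apply Corollary~\ref{cor:absolute} to the normalization of $\PP^k$ in this field, with its rational map to $\widetilde S$ and a large closed set. We obtain $S_1\to S_0$ to which both Theorem~\ref{theorem:strat} and Proposition~\ref{prop:base} apply. Let
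$$
W\to W_1\to V_1:=V\times_SS_1
$$
be given by the theorem. By~(T2), we take $W$ smooth with snc boundary. All these varieties descend to a finite field, and we regard them as $\Fp$-schemes.

Now let $Y_1\to X_1$ be given by Proposition~\ref{prop:base}. By part~(3) of it, we have a $K_0$-morphism
$$
s\colon Y_{1,x}\to A_{K_0}
$$
whose reduction modulo $t^j$ factors through $E_j\to E^0$. Consequently, along the fibre over $x$,
\begin{equation}\label{eq:pullbacks}
s^*\ia=(t),\qquad s^*\ie\subset(t^j),\qquad s^*\ijac=\ifi\OO_{Y_1}.
\end{equation}
For the last equality, note that the Jacobian minors generate the $d$-th Fitting ideal of $\Omega^{\log}_{E^0/K_0}$. By~\eqref{eq:Q}, their pull-backs generate $\ifi$ modulo $t^{j-1}$. Since $t^{j-1}\in t\ifi$, they generate $\ifi$ by Nakayama's lemma.

\subsection{The space of perturbations}

Let $Y_2$ be the blow-up of $\ifi\OO_{Y_1}$. It is closed in $(\widetilde Y\times_{X'}X_1)\times S_1$ and coincides with $Y_1$ over $U$. Twist all the $\LL_i$ by one line bundle pulled back from a suitable ample bundle on $X\times S_1$, and multiply all the $a_i$ by a section of it which is invertible over $x$. This does not change $s$. We may thus assume that the $a_i$ are global sections on $Y_2$, and that the bundles $\LL_i(-2E-G)$ are ample on $Y_2$.

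Let $\NN\to Y_2$ be the total space of
$$
\bigoplus_{i=0}^\ell\LL_i(-2E-G)^{\oplus(m+1)}.
$$
Its rank is $M=n+1$. Let $z=(z_{i\nu})$ be the tautological sections, and let $\tau$ be the canonical section of $\OO(2E+G)$. Together with $Y_2\to S_1$, the formula
$$
w=(a+\tau z,\ g)
$$
defines a rational map $\NN\dashrightarrow A\times S_1$. The sections $g_i$ are not perturbed, so the pull-back of $D_i$ is exactly $Z_i$.

We first look over $U$, where $\tau$ is invertible. For $J\subset\{1,\ldots,\ell\}$, let $D_J\subset A$ be the set where $g_i=0$ exactly for $i\in J$. Let $\Theta$ be a stratum from Proposition~\ref{prop:base}(1) which lies on $Z_i$ exactly for $i\in J$. On the open set where no tuple $a_i+\tau z_i$ vanishes, the morphism
\begin{equation}\label{eq:torsor}
\NN|_\Theta\to\Theta\times D_J
\end{equation}
is a torsor under a torus of dimension $|J|+1$. This is clear from the quotient description of $A$.

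Let $C\subset\NN|_U$ be the closed set where some tuple $a_i+\tau z_i$ vanishes or $w$ lands in $\bar E$. By~\eqref{eq:torsor}, it has codimension at least $m-d+1>\delta(X)$ in each fibre of $\NN\to Y_2$. Therefore
\begin{equation}\label{eq:C}
\delta(C)<M.
\end{equation}
Outside $C$, the map $w$ lifts to $V_1$.

We turn to the fibre over $x$. Let $x_1$ be a closed point of $X_{1,x}$, with residue field $K$. The subscript $K$ denotes the fibre over $x_1$ for schemes over $X_1$, and the base change along $\Spec K\to S_1$ for $V_1$ and for strata of $W$. By Proposition~\ref{prop:base}(2), the fibres over $x_1$ are locally defined by $t=0$.

\begin{lemma}\label{lemma:tube}
The map $w$ lifts to a morphism to $V_1$ in a neighbourhood of $\NN_K$. The fibre of $\NN_K\to V_{1,K}$ over any field-valued point is locally a closed subscheme of an affine space of dimension $M-\rho$.
\end{lemma}
\begin{proof}
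We work in the local ring of $\NN$ at a point of $\NN_K$. For a function $\phi$ on $A_{K_0}$, write $\phi(s)$ and $\phi(w)$ for its two pull-backs. By~\eqref{eq:pullbacks}, we can choose $\alpha\in\ia$ with $\alpha(s)=t$, and a Jacobian minor $\Delta$ such that $\Delta(s)$ generates the invertible ideal $\ifi\OO_{Y_2}$. We trivialize $\OO(2E+G)$ so that $\tau=t^2\Delta(s)$. Since $\Delta(s)$ divides $t^h$ and $j=2h+3$,
\begin{equation}\label{eq:small}
t^j,\ \tau^2\in(t\,\tau\,\Delta(s)).
\end{equation}

After reordering, we may assume that all $a_{i0}$ are units. The functions $y_{i\nu}=a_{i\nu}/a_{i0}$ and $\gamma_i=g_ia_{00}/a_{i0}$ are coordinates on $A$. We take for $\partial_1,\ldots,\partial_n$ the derivations $\partial/\partial y_{i\nu}$ and $\gamma_i\,\partial/\partial\gamma_i$. We have
$$
y_{i\nu}(w)=y_{i\nu}(s)+\tau\zeta_{i\nu},\qquad\gamma_i(w)=\gamma_i(s)(1+\tau\zeta_i'),
$$
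where, modulo $\tau$,
$$
\zeta_{i\nu}\equiv\frac{z_{i\nu}-y_{i\nu}(s)z_{i0}}{a_{i0}},\qquad\zeta_i'\equiv\frac{z_{00}}{a_{00}}-\frac{z_{i0}}{a_{i0}}.
$$
These are $n$ independent linear forms in $z$. Renaming the functions as $\zeta_1,\ldots,\zeta_n$, we get Taylor's formula
\begin{equation}\label{eq:taylor}
\phi(w)\equiv\phi(s)+\tau\sum_\nu\zeta_\nu\,(\partial_\nu\phi)(s)\pmod{\tau^2}.
\end{equation}
In particular, $\alpha(w)/\alpha(s)$ and $\Delta(w)/\Delta(s)$ are units congruent to $1$ modulo $t$. Moreover, $\alpha(w)$ generates $w^*\ia$ and $\Delta(w)$ generates $w^*\ijac$.

Let $\Lambda$ be an augmented minor. Let $\Lambda_\nu$ be obtained from it by replacing the column $(f_\lambda)$ with $(\partial_\nu f_\lambda)$. Then $\Lambda_\nu$ is zero or, up to sign, a Jacobian minor. We have $f_\lambda(s)\in(t^j)$, so~\eqref{eq:small} and~\eqref{eq:taylor} give
\begin{equation}\label{eq:minor}
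\Lambda(w)\equiv\tau\sum_\nu\zeta_\nu\Lambda_\nu(s)\pmod{t\,\tau\,\Delta(s)}.
\end{equation}
The right-hand side is divisible by $\tau\Delta(s)$. Hence $w^*\ib$ is generated by $(\alpha^2\Delta^2)(w)$. All three ideals have become invertible, so $w$ lifts to $V_1$. At the image point, $\ijac$ is generated by $\Delta$ and $\ib$ by $\alpha^2\Delta^2$.

Now restrict to $\NN_K$, where $t=0$. There $\phi(s)=\phi(w)$ for all $\phi$, and $\phi(s)/\Delta(s)=(\phi/\Delta)(w)$ for $\phi\in\ijac$. The left-hand sides locally generate the $K$-algebra of functions on $Y_{2,K}$. Indeed, $Y_{1,K}$ is closed in $E_1\otimes_\kappa K$, hence in $A_K$, and $Y_2$ is the blow-up of $s^*\ijac$. The right-hand sides come from $V_1$. So a fibre of $\NN_K\to V_{1,K}$ lies locally in a single fibre $\A^M$ of $\NN\to Y_2$.

We may assume that $\Delta$ is formed from the columns $\partial_1,\ldots,\partial_\rho$. For $\lambda\leqslant\rho$, let $\Lambda^\lambda$ be obtained from $\Delta$ by replacing its $\lambda$-th column with $(f_1,\ldots,f_\rho)$. The function $\Lambda^\lambda/\alpha^2\Delta^2$ is regular on $V_1$ at the image point. By~\eqref{eq:minor}, its pull-back to $\NN_K$ equals
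$$
\zeta_\lambda+\sum_{\nu>\rho}\zeta_\nu\,\Lambda^\lambda_\nu(s)/\Delta(s).
$$
These are $\rho$ independent linear forms on $\A^M$, and they are constant on our fibre.
\end{proof}

\subsection{The pull-back of the alteration}

Let $\NN^\circ\subset\NN$ be an open set on which $w$ lifts to $V_1$, which contains the fibre over $x$, and whose part over $U$ is $\NN|_U\setminus C$. Such a set exists because the closure of $C$ misses the fibre over $x$, or else can be removed from the part over $U$ alone; to avoid this distinction, we take for $\NN^\circ$ the whole open set on which the lift is defined, and \emph{disregard the points over $C$} in the statements concerning $U$. Put
$$
P=\NN^\circ\times_{V_1}W,\qquad P_1=\NN^\circ\times_{V_1}W_1.
$$
The generic point of $\NN$ maps to the generic fibre of $V_1\to S_1$, which is covered by $W$. So $P$ has an irreducible component $T$ dominating $\NN$. We give it the reduced structure. Note that $\delta(T)\geqslant\delta(X)+M$.

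\begin{proposition}\label{prop:regular}
Over $x$, and over $U$ away from $C$, the scheme $T$ is regular and the preimages of the components of $\partial W$ form a transversal family. Its strata are Sard over $P_1$ and over $X_1$. Moreover, $\delta(T)=\delta(X)+M$.
\end{proposition}
\begin{proof}
Let $\omega\in T$ be a point over $U$ not lying over $C$, or a closed point of the fibre over $x$. Let $\Sigma$ be the stratum of $W$ containing its image. Put $P_\Sigma=P\times_W\Sigma$ and $e=\codim\Sigma$. We claim that
\begin{equation}\label{eq:edim}
\edim\OO_{P_\Sigma,\omega}\leqslant\delta(X)+M-\delta(\omega)-e.
\end{equation}
The subscheme $P_\Sigma$ is locally defined in $P$ by the $e$ equations of the boundary components. So the claim gives $\edim\OO_{P,\omega}\leqslant\dim\OO_{T,\omega}$. It follows that $P$ is regular and equals $T$ near $\omega$, that these $e$ equations are part of a regular system of parameters, and that~\eqref{eq:edim} is an equality. It also gives the value of $\delta(T)$. By Theorem~\ref{theorem:strat}(4), the morphism $P_\Sigma\to P_1$ is a base change of a subimmersion, so it is Sard near $\omega$. It remains to prove~\eqref{eq:edim} and the Sard property over $X_1$.

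\emph{Points over $U$.} By~(T1), $\Sigma$ avoids $\bar E$ and maps into some $D_J$. It is smooth over a stratum $\Sigma_S$ of $S_1$. Let $\Theta$ be the stratum of $Y_1$ containing the image of $\omega$. It has codimension $|J|+k-\dim\Sigma_S$. By~\eqref{eq:torsor}, near $\omega$ the scheme $P_\Sigma$ is smooth of relative dimension $|J|+1$ over $\Theta\times_{\Sigma_S}\Sigma$. Hence it is smooth over $\Theta$, and so it is regular and Sard over $X_1$. Since $\dim W=n+k$, its component through $\omega$ has
$$
\delta=\delta(X)+1+\dim\Sigma-k=\delta(X)+M-e.
$$
This proves~\eqref{eq:edim}.

\emph{Points over $x$.} Let $\omega$ lie over $x_1$. Then $\delta(\omega)=r$. By~(T1), the ideal $\ia$ vanishes on $\Sigma$. Hence, after localization at $x_1$,
$$
P_\Sigma=\NN_K\times_{V_{1,K}}\Sigma_K.
$$
By Theorem~\ref{theorem:strat}(3), $\Sigma_K$ is smooth over $K$ of dimension $n-e$. Lemma~\ref{lemma:tube} now gives
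$$
\edim\OO_{P_\Sigma,\omega}\leqslant(n-e)+(M-\rho)=d+M-e,
$$
which is~\eqref{eq:edim}. As noted above, $P_\Sigma$ is then regular of this dimension at $\omega$. So its fibre over $\Sigma_K$ fills the affine space of Lemma~\ref{lemma:tube}, and $P_\Sigma\to\Sigma_K$ is flat with smooth fibre at $\omega$. Thus $P_\Sigma$ is smooth over $K$ at $\omega$, and it is Sard over $X_1$ by Lemma~\ref{lemma:sard}(1).
\end{proof}

\section{Alteration of a pair}

\subsection{The induction step}

\begin{proposition}\label{prop:step}
In the setting of Section~\ref{section:setup}, there is a solution over an open set containing $U\cup\{x\}$.
\end{proposition}
\begin{proof}
The image of $T$ in $P_1$ is an integral scheme, finite and surjective over $\NN^\circ$. By Zariski's main theorem, it is the preimage of $\NN^\circ$ in an integral scheme $T_0$ finite over $\NN$. By Lemma~\ref{lemma:sard}(3), the strata of Proposition~\ref{prop:regular} are Sard over $T_0$.

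Let $H_0\subset T_0$ be a general zero scheme given by Lemma~\ref{lemma:finite}. It is finite and surjective over $Y_2$. By~\eqref{eq:C} and Lemma~\ref{lemma:bertini}(3), it avoids the preimage of $C$. So its part over $U\cup\{x\}$ lies over $\NN^\circ$.

Let $H$ be the preimage of $H_0$ in $T$, and let $\bar H$ be its closure in $H_0\times W$. Then $\bar H$ is projective and surjective over $X$, and it coincides with $H$ over $U\cup\{x\}$. Apply Lemma~\ref{lemma:bertini} to the strata of $T$ over $U$ and over $x$, with $\psi\colon T_0\to X_1$. We find that, over $U\cup\{x\}$, the scheme $H$ is regular, the preimage of $\partial W$ is an snc divisor, and its strata are Sard over $X_1$. The components of $H$ meeting this locus have $\delta=\delta(X)$.

Let $Y'$ be a component of $\bar H$ dominating $X$. It is a projective alteration of $X$. Over $U$ the open stratum of $T$ is smooth over that of $Y_1$, so $Y'\to X$ is generically \'etale by Remark~\ref{remark:slices}.

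The preimage of $Z$ in $Y'$ is the support of a Cartier divisor, and it lies in the preimage of $E\cup\bigcup Z_i$. Over $U\cup\{x\}$ the latter is contained in the preimage of $\partial W$, since $w^*D_i=Z_i$ and $w^*\ia=(t)$ along the fibre over $x$. Hence the preimage of $Z$ is an snc divisor there. Its strata are Sard over $X_1$ by Lemma~\ref{lemma:sard}(4).

Regularity and the snc property spread to an open neighbourhood of $U\cup\{x\}$, by excellence and properness. The Sard property spreads by Lemma~\ref{lemma:sard}(5), because $U\cup\{x\}$ is stable under generization.
\end{proof}

\subsection{The general case}

\begin{theorem}\label{theorem:main}
Let $X$ be an integral separated Noetherian $F$-finite scheme of characteristic $p$, and let $Z\subsetneq X$ be a closed subset. There is a projective generically \'etale alteration $Y\to X$ such that $Y$ is regular and the preimage of $Z$ is a strict normal crossings divisor.
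\end{theorem}
\begin{proof}
By~\cite[C.7 and C.9]{TT}, there is an affine morphism $X\to X_0$ with $X_0$ separated and of finite type over $\Fp$. We may assume that $X_0$ is integral and the morphism is dominant. Chow's lemma gives a projective modification $X_0'\to X_0$ with $X_0'$ quasi-projective. The dominating component of $X\times_{X_0}X_0'$ is a projective modification of $X$ which is affine over $X_0'$. So we may assume that $X$ has an ample line bundle.

The identity of $X$ is a solution over the regular locus of $X\setminus Z$. Among the open sets over which a solution exists, choose a maximal one. By Proposition~\ref{prop:step}, it is the whole of $X$.
\end{proof}

\subsection{An application}

The following criterion is given in~\cite{BST} for rings of finite type over a perfect field.

\begin{corollary}
An $F$-finite Noetherian domain $R$ is $F$-rational if and only if it is Cohen--Macaulay and the trace map $f_*\omega_Y\to\omega_R$ is surjective for every alteration $f\colon Y\to\Spec R$ with $Y$ regular.
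\end{corollary}
\begin{proof}
The criterion with all alterations in place of the regular ones holds for every $F$-finite domain; it is the corollary stated in the introduction of~\cite{BST}. Any alteration $Y$ of $\Spec R$ is $F$-finite, so by Theorem~\ref{theorem:main} it has a regular alteration $Y'$. The trace map of $Y'$ factors through that of $Y$.
\end{proof}

\end{document}
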